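\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{times,amsmath,amsthm,amssymb,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\ud}{\mathrm d}
\newcommand{\df}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Uniqueness implies robustness for quadratic BSDE systems]{Uniqueness implies robustness for quadratic BSDE systems:\\ close enough is good enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

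\begin{abstract}
We study the robustness of multidimensional BSDEs with quadratic growth, for bounded terminal values of any size that may depend on the whole Brownian path. Under structural conditions of Xing--\v Zitkovi\'c type, we prove that a bounded process which nearly solves the equation is close in law to an exact solution with the same data. As a consequence, uniqueness for a given terminal value is equivalent to continuous dependence at that value. It also forces the convergence of every consistent and stable approximation driven by general, possibly discrete--time, martingales. An example shows that this principle fails for bounded H\"older generators.
\end{abstract}

\maketitle

\section{Introduction}

Backward stochastic differential equations (BSDEs) go back to Bismut \cite{Bis} in the linear case and to Pardoux and Peng \cite{PP} in the Lipschitz one. Given a Brownian motion $W$, a horizon $T$, a terminal value $\xi$ and a generator $f$, one looks for adapted processes $(Y,Z)$ such that
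\begin{equation}\label{bsde}
Y_t=\xi+\int_t^Tf(s,Y_s,Z_s)\ud s-\int_t^TZ_s\ud W_s,\quad t\in[0,T].
\end{equation}
This equation can rarely be solved explicitly, and its data are seldom known exactly. Robustness, the property that solutions of nearby equations are close to a solution of \eqref{bsde}, is therefore as basic as wellposedness.

For Lipschitz generators the question is well understood. Briand, Delyon and M\'emin \cite{BDM} replaced $W$ by martingales, each with its own filtration. Papapantoleon, Possama\"i and Saplaouras \cite{PPS1} built a wellposedness theory that covers discrete and continuous time at once, and proved the corresponding stability theorem in \cite{PPS2}. In dimension one, comparison arguments reach further; see Kobylanski \cite{Kob} for quadratic generators and Jia and Yu \cite{JY} for continuous ones.

Systems with quadratic growth, which appear in Peng's list of open problems \cite{Peng}, are much harder. They describe Nash and Radner equilibria. Tevzadze \cite{Tev} solved them for small data, and Frei and dos Reis \cite{FdR} showed that some structure is needed for large data. Xing and \v Zitkovi\'c \cite{XZ} identified a broad structure that suffices in the Markovian case. Non--Markovian results include those of Hu and Tang \cite{HT}, Harter and Richou \cite{HR}, Jackson and \v Zitkovi\'c \cite{JZ}, and Fan, Hu and Tang \cite{FHT}. Recently, Wang \cite{Wang} showed for a two--player game that uniqueness holds for some bounded terminal values and fails for others. Hence no stability estimate can hold throughout this class.

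For forward equations no estimate is needed, since uniqueness by itself implies the convergence of approximations; see Kaneko and Nakao \cite{KN} and Kurtz and Protter \cite{KP}. The proof is by compactness, and it does not carry over to \eqref{bsde}. The integrands $Z^n$ of approximate solutions may oscillate or concentrate, and their weak limits need not solve the equation.

In this paper we show that the principle is nevertheless true for quadratic systems. Our main result, Theorem \ref{thm:main}, does not assume uniqueness. It says that approximate solutions are always close, in law, to exact solutions of the same equation in the Brownian filtration. When the solution is unique, for whatever reason, we deduce continuous dependence on the terminal value and convergence of the least--squares (``deep BSDE'') method. We also obtain a convergence theorem in the spirit of Lax and Richtmyer \cite{LR} for approximations in the framework of \cite{PPS1}. There is no smallness or Markov assumption.

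The proof does not take a limit of the given approximations. We follow one of them until it has spent a fixed amount of energy $\int|Z|^2\ud t$. Its state then lies in a compact set, and so it is usually close to the states of infinitely many better approximations. We switch to these, and remove the mismatch by solving backwards. This is harmless because the energy spent so far is bounded. Repeating the operation gives a Cauchy sequence. The main obstacle is that the better approximations may have passed through the relevant state slightly too early. We overcome it by speeding up the Brownian motion on a few short intervals.

Section \ref{sec:prel} collects the tools. Section \ref{sec:main} states the main theorem, compares it with earlier work and proves it. Section \ref{sec:app} gives the applications, and auxiliary proofs are in the appendices.

\subsection*{Notation}
Solutions take values in $\R^d$ and $W$ in $\R^m$. Vectors and matrices carry the Euclidean norm, $z^i$ is the $i$--th row of $z\in\R^{d\times m}$, and $B_M$ is the closed ball of radius $M$ in $\R^d$. We write $D^2h(x)[z]:=\mathrm{Tr}[z^\top D^2h(x)z]$. The constant $C$ may change from line to line, and depends only on $f$, $T$ and the radius $M$ in force.

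\section{Preliminaries}\label{sec:prel}

\subsection{The stochastic basis}
Let $W$ be the canonical process on $\Omega:=C(\R_+;\R^m)$ under the Wiener measure $\Pm$. Let $(\G_t)$ be its augmented filtration and $\E_t:=\E[\,\cdot\,|\G_t]$. All martingales are continuous and all stopping times are predictable. Stopping times and adapted c\`adl\`ag processes have versions that are non--anticipative functionals of the path, and we always use these. The spaces $\mathcal S^2$ and $\mathbb H^2$ are the usual ones, with squared norms $\E[\sup_{t\le T}|Y_t|^2]$ and $\E\int_0^T|Z_t|^2\ud t$. We put
\[
\mathbb L:=L^1([0,T];\R^d),\qquad \|Y\|:=\E\int_0^T|Y_t|\ud t .
\]
We denote by $\mathbf d$ the Wasserstein distance between laws on $C([0,T];\R^m)\times\mathbb L$ for the cost $1\wedge(\sup|w-w'|+\int|y-y'|\ud t)$. It metrizes weak convergence.

Let $\zeta$ be a measurable map from $\Omega$ to a separable metric space. By Lusin's theorem, for every $\eps>0$ there is $r>0$ such that any two Brownian motions $W',W''$ on a common space satisfy
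\begin{equation}\label{lusin}
\Pm\big[\mathrm{dist}(\zeta(W'),\zeta(W''))>\eps\big]\le\eps+\Pm\big[\sup|W'-W''|>r\big].
\end{equation}

\subsection{Stable convergence}
We recall two facts from the theory of Young measures; see \cite{CRV}. Every sequence $(p_n)$ of random variables in a compact metric space has a subsequence that converges \emph{stably} to a random probability measure $\mu$. This means that $\E[\zeta\varphi(p_n)]\to\E[\zeta\mu(\varphi)]$ for bounded measurable $\zeta$ and continuous $\varphi$. Along it, for every random open set $O$ with measurable graph,
\begin{equation}\label{port}
\liminf_n\Pm[p_n\in O]\ge\E[\mu(O)].
\end{equation}
Apply this to a fixed open set on the event that $p_n$ avoids it for all $n\ge j$, with $O$ empty off that event. Using a countable base, we see that almost surely \emph{every point of the support of $\mu$ is a cluster point of $(p_n)$}.

\subsection{A lemma on accelerations}
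An \emph{acceleration} consists of $[0,\infty]$--valued stopping times $\rho_1,\dots,\rho_k$ and constants $\delta_i>0$, $\kappa_i\ge1$, with $\rho_{i+1}\ge\rho_i+\delta_i$. Its \emph{windows} are the intervals $I_i:=(\rho_i,\rho_i+\delta_i)$, and its \emph{size} is $\sum_i\sqrt{\delta_i}$. We set
\[
\phi(t):=\begin{cases}\rho_i+\big(\kappa_i(t-\rho_i)\big)\wedge\delta_i,&t\in I_i,\\ t,&\text{otherwise},\end{cases}
\qquad \psi(u):=\inf\{t:\phi(t)\ge u\},
\]
and define $\wt W$ by $\wt W_{\phi(t)}=\int_0^t\sqrt{\phi'}\,\ud W$. By L\'evy's theorem $\wt W$ is a Brownian motion. Its whole path over $I_i$ is known at time $\rho_i+\delta_i/\kappa_i$.

For any random object $\zeta$ on $\Omega$ we write $\wt\zeta:=\zeta(\wt W)$. If $Y$ is adapted and $\tau$ is a stopping time, then $\wt Y_{\phi(\cdot)}$ is adapted and $\psi(\wt\tau)$ is a stopping time. For predictable $Z$, the time--change formula gives $\int_0^{\phi(t)}\wt Z\ud\wt W=\int_0^t\sqrt{\phi'}\wt Z_\phi\ud W$.

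Outside the windows $W$ and $\wt W$ have the same increments, so $\E[\sup|\wt W-W|]$ is at most a constant times the size. By \eqref{lusin},
\begin{equation}\label{small}
\wt\zeta\longrightarrow\zeta\ \text{ in probability as the size tends to }0 .
\end{equation}
The next lemma, proved in Appendix \ref{app:acc}, lets us run through a neighbourhood of each of several stopping times before that time has arrived.

\begin{lemma}\label{lem:acc}
Let $0<\theta_1<\dots<\theta_k$ be finite stopping times and let $\eps>0$. There is an acceleration of size less than $\eps$ such that, with probability greater than $1-\eps$,
\begin{equation}\label{good}
\wt\theta_i\in I_i\quad\text{and}\quad\rho_i+\delta_i/\kappa_i<\theta_i<\rho_i+\delta_i,\qquad i=1,\dots,k .
\end{equation}
\end{lemma}

\section{Quadratic systems and their approximate solutions}\label{sec:main}

\subsection{Formulation of the problem}
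The terminal value $\xi$ is bounded and $\G_T$--measurable. The generator $f:[0,T]\times\Omega\times\R^d\times\R^{d\times m}\to\R^d$ is predictable. The following conditions are required for every $M>0$, all $(t,\omega)$, all $y,y'\in B_M$ and all $z,z'$.

\begin{enumerate}[label=\textbf{(F\arabic*)},leftmargin=*]
\item\label{F1} There is a predictable process $\alpha\ge1$ with $\E\int_0^T\alpha_t^2\ud t<\infty$ such that
\[
|f(t,y,z)-f(t,y',z')|\le C_M(\alpha_t+|z|+|z'|)^2|y-y'|+C_M(\alpha_t+|z|+|z'|)|z-z'| .
\]
\item\label{F2} We have $f=q+g$, where $q$ is predictable and continuous in $(t,y,z)$, and, for all $\lambda\ge0$ and $\eps>0$,
\[
q(t,y,\lambda z)=\lambda^2q(t,y,z),\qquad |q|\le C_M|z|^2,\qquad |g|\le\eps|z|^2+C_{M,\eps}.
\]
\item\label{F3} There are vectors $a_1,\dots,a_J$ that positively span $\R^d$ and a constant $\ell\geq0$, all independent of $M$, such that
\[
a_j\cdot f(t,y,z)\le\ell+\ell(1+|z|)|z^\top a_j|,\qquad j=1,\dots,J .
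\]
\item\label{F4} There is $h=h_M\in C^2(\R^d)$ with $h(0)=0$ and $Dh(0)=0$ such that
\[
\tfrac12D^2h(x)[z]-\lambda\,Dh(x)\cdot f(t,y,z)\ge|z|^2-C_M,\qquad x\in B_{2M},\ \lambda\in[0,1].
\]
\end{enumerate}

Condition \ref{F1} is the usual local Lipschitz condition for quadratic equations, with a stochastic Lipschitz coefficient $\alpha$. Condition \ref{F2} holds, for instance, for a quadratic form in $z$ with bounded continuous adapted coefficients, plus a subquadratic term. Conditions \ref{F3} and \ref{F4} are versions of the \emph{a priori} boundedness and Lyapunov conditions of \cite{XZ}. The following criteria are checked in Appendix \ref{app:lyap}.

\begin{lemma}\label{lem:lyap}
Assume \ref{F2}. Then \ref{F4} holds in each of the following cases.
\begin{enumerate}[label={\rm(\roman*)}]
\item $a_j\cdot f\le\ell(1+|z^\top a_j|^2)$ for a positively spanning family $(a_j)$. This also implies \ref{F3}.
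\item $|q^i|\le C_M\big(|z^i||z|+\sum_{j<i}|z^j|^2\big)$ for each $i$, which is the structure of Bensoussan and Frehse {\rm\cite{BF}}.
\end{enumerate}
\end{lemma}

\begin{definition}
A \emph{solution} is a pair $(Y,Z)$ satisfying \eqref{bsde}, with $Y$ bounded, continuous and adapted, $Z$ predictable and $\int_0^T|Z|^2\ud t<\infty$ a.s. We denote by $\mathfrak S$ the set of laws of $(W,Y)$, as $(Y,Z)$ ranges over the solutions.

An \emph{approximating sequence} consists of uniformly bounded adapted c\`adl\`ag processes $Y^n$ and predictable processes $Z^n$, with $\int_0^T|Z^n|^2\ud t<\infty$ a.s., such that
\[
|Y^n_T-\xi|+\sup_{t\le T}|R^n_t|\longrightarrow0\ \text{ in probability},
\]
where the \emph{remainder} is
\[
R^n_t:=Y^n_t-Y^n_0+\int_0^tf(s,Y^n_s,Z^n_s)\ud s-\int_0^tZ^n_s\ud W_s .
\]
\end{definition}

\subsection{Robustness: statement}

\begin{theorem}\label{thm:main}
Let \ref{F1}--\ref{F4} hold. Then $\mathfrak S$ is non--empty, and every approximating sequence satisfies
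\begin{equation}\label{shadow}
\mathbf d\big(\mathrm{Law}(W,Y^n),\mathfrak S\big)\longrightarrow0 .
\end{equation}
If \eqref{bsde} has only one solution $(Y,Z)$, then
\begin{equation}\label{strong}
\sup_{t\le T}|Y^n_t-Y_t|+\int_0^T|Z^n_t-Z_t|^2\ud t\longrightarrow0\quad\text{in probability}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:equiv}
Let \ref{F1}--\ref{F4} hold and let $(Y,Z)$ be a solution. The following are equivalent.
\begin{enumerate}[label={\rm(\roman*)}]
\item There is no other solution with terminal value $\xi$.
\item Every approximating sequence satisfies \eqref{strong}.
\item If uniformly bounded terminal values $\xi^n$ tend to $\xi$ in probability, then every choice of solutions for $\xi^n$ tends to $(Y,Z)$ in $\mathcal S^2\times\mathbb H^2$.
\end{enumerate}
\end{corollary}

\subsection{Comparison with the literature}

\subsubsection{A counterexample}
For forward equations, continuity of the coefficients is enough for uniqueness to imply robustness. For systems of BSDEs it is not. Every bounded generator satisfies \ref{F2}--\ref{F4}, so the next result shows that \ref{F1} cannot be dropped.

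\begin{proposition}\label{prop:ex}
Let $d=2$, $m=1$, $T=4$ and $\xi=0$. There is a bounded deterministic generator $f(t,y)$, $\frac12$--H\"older in $y$ uniformly in $t$, for which \eqref{bsde} has exactly one solution and \eqref{shadow} fails.
\end{proposition}

\begin{proof}
Cut $[0,4)$ into consecutive blocks. Block $k\ge1$ consists of four consecutive intervals $J_1,\dots,J_4$ of length $\delta=2^{-k}$. Let $r$ be the time left until the end of the current interval. We define $f$ and a continuous function $\bar y$, with $\bar y(4)=0$, by
\[
\begin{array}{c|ccc}
 &f^1&f^2&\bar y\\ \hline
J_1&\frac2r\min\{(y^1)^+,r^2\}&0&r^2\\
J_2&-(|y^2|\wedge1)&0&0\\
J_3&-\delta/4-(\delta^2-|y^2|)^+&0&\delta(\delta-r)/4\\
J_4&0&\frac2r\,\mathrm{sgn}(y^2)\min\{|y^2|,r^2,4(y^1)^+\}&\delta^2/4
\end{array}
\]
The two singular entries are bounded by $2r$ and have Lipschitz constant $O(1/r)$, which gives the H\"older bound.

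Let $Y$ be a solution. Since $f^1\le-\bar y'$, we have $\bar y(t)-Y^1_t=\E_t\int_t^T(-\bar y'-f^1)\ud s\ge0$. The continuous process $Y^2$ cannot both vanish on $J_2$ and satisfy $|Y^2|\ge\delta^2$ on $J_3$. Hence $Y^1<0$ a.s.\ at the right end of each $J_1$. On $J_1$, the process $Y^1/r^2\le1$ is a local martingale as long as it is positive, and it must reach $0$ before the end. By optional stopping, $Y^1\le0$ on each $J_1$. As $Y^1$ is a martingale on $J_4$, also $Y^1\le0$ there. Thus $f^2(t,Y_t)=0$ and $Y^2=0$. Moreover $f^1(t,Y_t)$ equals $-\delta/4-\delta^2$ on $J_3$ and $0$ elsewhere. This determines $Y$, and the resulting process is a solution.

Now let $\epsilon$ be the sign of the increment of $W$ over the last $\delta/n$ units of time of $J_2$. Let $b^n$ equal $0$ on $J_1$, $\delta^2\E_t[\epsilon]$ on $J_2\cup J_3$, and $\epsilon r^2$ on $J_4$. The process $(\bar y,b^n)$ solves the equation except on those short intervals, so its remainder is $O(1/n)$. Its first component is the fixed function $\bar y\ne Y^1$.
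\end{proof}

The spurious limit has a simple description. If independent signs are revealed at the left ends of the intervals $J_3$, the same formulae give an exact solution with an orthogonal martingale, in the sense of \cite{PPS1}. The approximations detect a stochastically discontinuous filtration that the equation itself does not see.

\subsubsection{Related literature}
Jia and Yu \cite{JY} proved that uniqueness and continuous dependence are equivalent for scalar equations with continuous generators of linear growth. They use minimal and maximal solutions, which systems do not have, and Proposition \ref{prop:ex} shows that robustness can fail in that class when $d=2$.

For quadratic systems, the stability results of \cite{HR}, \cite{JZ} and Horst, Schmidek and Zhang \cite{HSZ} use, respectively, a quantitative BMO bound, a triangular structure and weak interaction. The H\"older estimates of \cite{XZ} give compactness, but only for Markovian data.

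The closest work is \cite{Wang}. It treats $d=2$, $m=1$ and $f^i=z^i(z^1+z^2)-c_i(z^i)^2$, a generator that satisfies \ref{F1}--\ref{F4}. It proves existence for all bounded $\xi$, gives examples of non--uniqueness, and obtains property (iii) of Corollary \ref{cor:equiv} on a dense $G_\delta$ set of terminal values. Our corollary identifies exactly where (iii) holds, and \eqref{shadow} describes what happens elsewhere. The existence proof in \cite{Wang} also pastes solutions at stopping times, using sets of limit values of approximate solutions, by a method tailored to that generator. For us existence is a by--product.

Compared with \cite{PPS1,PPS2}, we allow quadratic growth and use no exponential weights. On the other hand our limit equation is Brownian, and jumps occur only in the approximations. We obtain no rate of convergence, and we do not know whether \ref{F2} can be weakened to a growth bound.

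\subsection{\textit{A priori} estimates}
From now on \ref{F1}--\ref{F4} are in force. Let $\sigma_0\le\sigma\le T$ be stopping times. An \emph{$M$--process} on $[\sigma_0,\sigma]$ is an adapted c\`adl\`ag process with values in $B_M$ such that
\[
\ud Y_t=-f(t,Y_t,Z_t)\ud t+Z_t\ud W_t+\ud V_t ,
\]
with $V$ adapted and of finite variation. Its \emph{defect} is $\df(Y):=\E\int_{(\sigma_0,\sigma]}|\ud V|$. A \emph{null sequence} is a sequence of $M$--processes on $[0,T]$, for some $M$, with $Y^n_T=\xi$ and with finite defects tending to $0$.

Put $|y|_a:=\max_ja_j\cdot y$, which is comparable to $|y|$. We say that $Y$ has \emph{level $c$} if $|Y_t|_a+\ell t\le c$ for all $t$. Levels are always taken larger than $\ell T$.

Taking $\lambda=0$ in \ref{F4} and scaling $z$ gives $\frac12D^2h(x)[z]\ge|z|^2$. Hence $|x|^2\le h(x)\le C|x|^2$ and $|Dh(x)|\le C|x|$ on $B_{2M}$. For $\G_{\sigma_0}$--measurable $x\in B_M$, It\^o's formula and localization give
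\begin{equation}\label{energy}
h(Y_{\sigma_0}-x)+\E_{\sigma_0}\int_{\sigma_0}^\sigma|Z|^2\ud t\le\E_{\sigma_0}\Big[h(Y_\sigma-x)+C(\sigma-\sigma_0)+C\int_{(\sigma_0,\sigma]}|\ud V|\Big].
\end{equation}
Before taking expectations, the same computation shows that $\int|Z|^2\ud t\le C+C\int|\ud V|+|\int Dh(Y)Z\ud W|$. So the energies $\int_0^T|Z^n|^2\ud t$ of a null sequence are uniformly integrable, and they are bounded in $L^2$ if $V^n=0$. All of this remains true when the drift $f(t,Y_t,Z_t)$ is replaced by $\lambda_tf(t,Y'_t,Z_t)$, with $\lambda_t\in[0,1]$ and $Y'_t\in B_M$.

The first lemma compares two processes when the energy of only one of them is under control.

\begin{lemma}\label{lem:ws}
Let $Y,Y'$ be $M$--processes on $[\sigma_0,\sigma]$, and let $A_t:=\int_{\sigma_0}^t(\alpha^2+|Z|^2)\ud s$. For each $L>0$ there is $\Gamma_L$, depending only on $L,M,f,T$, such that
\[
\E\int_{\sigma_0}^\sigma|Y_t-Y'_t|^2\ud t\le\Gamma_L\big(\E|Y_\sigma-Y'_\sigma|+\df(Y)+\df(Y')+\Pm[A_\sigma>L]\big).
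\]
\end{lemma}

\begin{proof}
Write $x=y'-y$, $\zeta=z'-z$ and $b=\alpha_t+|z|$. We claim that for some constant $\Lambda$,
\[
G:=\tfrac12D^2h(x)[\zeta]-Dh(x)\cdot\big(f(t,y',z')-f(t,y,z)\big)\ge-\Lambda(\alpha_t^2+|z|^2)h(x).
\]
By \ref{F1},
\[
G\ge|\zeta|^2-C|x|^2(b+|\zeta|)^2-C|x|(b+|\zeta|)|\zeta| .
\]
If $|x|\le r_0$, with $r_0$ small and fixed, Young's inequality gives $G\ge-Cb^2|x|^2$. If $|x|>r_0$, we use instead that $|f(t,y',z')-f(t,y',\zeta)|\le C(b+|\zeta|)|z|$ and $|f(t,y,z)|\le Cb^2$. By \ref{F4},
\[
G\ge|\zeta|^2-C(b+|\zeta|)|z|-Cb^2\ge-Cb^2 .
\]
Since $h(x)\ge r_0^2$ in this case, the claim follows.

Let $\nu:=\sigma\wedge\inf\{t:A_t>L\}$. It\^o's formula for $\mathrm e^{\Lambda A}h(Y'-Y)$ gives, for every $t$,
\[
\E\big[h(Y'_t-Y_t)\mathbf 1_{\{\sigma_0\le t\le\nu\}}\big]\le\mathrm e^{\Lambda L}\big(\E[h(Y'_\nu-Y_\nu)]+C\df(Y)+C\df(Y')\big).
\]
It remains to integrate in $t$ and to note that $\{\nu<\sigma\}\subset\{A_\sigma>L\}$.
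\end{proof}

The second lemma shows that convergence for $\|\cdot\|$ excludes both oscillation and concentration of the integrands.

\begin{lemma}\label{lem:closed}
If a null sequence converges for $\|\cdot\|$, then $(Y^n,Z^n)$ converges in $\mathcal S^2\times\mathbb H^2$ to a solution. The convergence in $\mathcal S^2\times\mathbb H^2$ also holds when the drift of $Y^n$ is multiplied by a predictable factor in $[0,1]$.
\end{lemma}

\begin{proof}
It suffices to argue along subsequences. We may then assume that $Y^n_t\to Y_t$ a.s.\ for $t$ in a countable dense set $D\ni T$. By \eqref{energy}, $h(Y_t-x)+Ct$, $t\in D$, is a submartingale for each $x\in B_M$. The functions $h(\cdot-x)$, with $x$ rational, separate the points of $B_M$. So $Y$ has one--sided limits along $D$.

For $t\in D\setminus\{T\}$ we have $h(Y_t-x)\le h(Y_{t+}-x)$ for all $x$ simultaneously. The choice $x=Y_{t+}$ gives $Y_t=Y_{t+}$, so $Y$ extends to a c\`adl\`ag process. Since martingales are continuous, the Doob--Meyer decomposition shows that submartingales only jump upwards. Thus $h(Y_{t-}-x)\le h(Y_t-x)$ for all $t$ and $x$. The choice $x=Y_t$ shows that $Y$ is continuous. Let $w$ be its modulus of continuity.

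Take a partition of mesh $\delta$ whose positive points $t_i$ lie in $D$. Apply \eqref{energy} between $t$ and the next point of the partition, with $x=Y_t$. This gives
\[
|Y^n_t-Y_t|^2\le C\,\E_t\Big[\sum_i|Y^n_{t_i}-Y_{t_i}|+w(\delta)+\delta+\int_0^T|\ud V^n|\Big].
\]
By Doob's maximal inequality $\sup|Y^n-Y|\to0$ in probability, and so in $L^2$. It\^o's formula for $|Y^n-Y^k|^2$ now yields
\[
\E\int_0^T|Z^n-Z^k|^2\ud t\le C\,\E\Big[\sup|Y^n-Y^k|\int_0^T(1+|Z^n|^2+|Z^k|^2)\ud t\Big]+C\df(Y^n)+C\df(Y^k).
\]
The right--hand side tends to $0$ because the energies are uniformly integrable. Finally, $f$ is continuous and of quadratic growth, so we can pass to the limit in the equation.
\end{proof}

The equation can be solved approximately from any stopping time. The proof is in Appendix \ref{app:solv}.

\begin{lemma}\label{lem:solv}
Let $\sigma\le T$ be a stopping time, and let $\eta$ be $\G_\sigma$--measurable with $|\eta|_a+\ell\sigma\le c$. For every $\eps>0$ there is a process $Y$ on $[0,\sigma]$, of level $c+\eps$, with $Y_\sigma=\eta$ and $\df(Y)\le\eps$.
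\end{lemma}

Lastly, approximating sequences can be replaced by null sequences. For later use we allow them to start at times $s_n$, the remainder being then computed from $s_n$.

\begin{lemma}\label{lem:red}
Let $(Y^n,Z^n)$ be an approximating sequence on $[s_n,T]$. There is a null sequence $(\bar Y^n,\bar Z^n)$ such that $\sup_{[s_n,T]}|\bar Y^n-Y^n|\to0$ in probability, and $\bar Z^n=Z^n$ on $[s_n,T]$ with probability tending to one.
\end{lemma}

\begin{proof}
Choose $\eps_n\to0$ with $\Pm[\sup|R^n|\ge\eps_n]\to0$, and let $\nu_n:=T\wedge\inf\{t:|R^n_t|\ge\eps_n\}$. On $[s_n,T)$ let $\bar Y^n$ be the continuous process $Y^n-R^n$ stopped at $\nu_n$, and set $\bar Y^n_T:=\xi$. These processes are uniformly bounded. By \eqref{energy} and the remark after it, $\E\int_{s_n}^{\nu_n}|Z^n|^2\ud t\le C$. By \ref{F1}, the defect is at most
\[
C\eps_n\E\int_{s_n}^{\nu_n}(\alpha^2+|Z^n|^2)\ud t+C\,\Pm[\nu_n<T]+\E|\bar Y^n_{T-}-\xi|\longrightarrow0 .
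\]
If $s_n>0$, extend $\bar Y^n$ to $[0,s_n]$ by Lemma \ref{lem:solv}.
\end{proof}

\subsection{Proof of the main theorem}
The central step shows that one member of a null sequence, once accelerated, stays close to an entire null sequence.

\begin{proposition}\label{prop:key}
Let $(Y^n)$ be a null sequence of level $c$, and let $\gamma\in(0,1]$. There are an index $n$, an acceleration of size at most $\gamma$, and a null sequence $(\bar Y^j)$ of level $c+\gamma$ such that
\[
\|\bar Y^j-\wt Y^n\|\le\gamma\quad\text{for every }j .
\]
\end{proposition}

\begin{proof}
Fix $M$ such that processes of level $c+1$ take values in $B_M$. For $s\in(0,T)$ and $L>0$ put
\[
\tau_n:=T\wedge\inf\Big\{t\ge s:\int_s^t(\alpha^2+|Z^n|^2)\ud u\ge L\Big\},\qquad p_n:=(\tau_n,Y^n_{\tau_n})\in E:=[0,T]\times B_M .
\]
By \eqref{energy} we can fix $s$ and $L$ so that
\begin{equation}\label{sL}
2M\big(s+T\,\Pm[\tau_n<T]\big)\le\gamma/2\quad\text{for all }n .
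\end{equation}
Passing to a subsequence, we assume that $\sum_n\df(Y^n)<\infty$ and that $p_n$ converges stably to some $\mu$. Let $S$ be the support of $\mu$. Let $\eps\in(0,\gamma)$. It will be chosen at the end, depending on $L$.

\medskip\noindent\emph{Step 1: states from which it is possible to switch.} Define the random set
\[
U:=\big\{(t,y)\in E:\ t<t'<t+\eps\text{ and }|y-y'|<\eps\text{ for some }(t',y')\in S\big\}\cup\big(\{T\}\times B_M\big),
\]
and let $U^\circ$ be its interior in $E$. The first set in the union is open, and the points of $S$ with time coordinate $T$ lie in $U^\circ$. Cover $B_M$ by finitely many cells of diameter less than $\eps$. If two points of $S\setminus U^\circ$ have space coordinates in the same cell, their times are equal or at least $\eps$ apart. So $S\setminus U^\circ$ has finitely many time coordinates. The restriction of $\mu$ to $E\setminus U^\circ$ is therefore carried by the jump times of
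\[
F_t:=\mu([0,t]\times B_M).
\]
The process $F$ is adapted. Indeed, if $\varphi$ is continuous and vanishes at times $\geq u$, then $\varphi(p_n)$, and hence its weak limit $\mu(\varphi)$, is $\G_u$--measurable.

Let $\theta_1<\dots<\theta_k$ be the successive times at which $F$ jumps by at least $1/k$, with $\theta_i:=T+i$ if there are fewer than $i$ of them. These are stopping times, and $\theta_1\ge s$. Let $\mu^i$ be the restriction of $\mu$ to $\{\theta_i\}\times B_M$, and put $\mu^0:=\mu-\sum_{i=1}^k\mu^i$. The open sets $U_r:=\{p:\mathrm{dist}(p,E\setminus U)>r\}$ increase to $U^\circ$ as $r\downarrow0$. We can thus fix $k$, and then $r>0$, so that
\[
\E[\mu^0(E\setminus U_r)]<\eps .
\]
Let $O_i$ be the open $\eps$--neighbourhood of $\{y:(\theta_i,y)\in S\}$. Then $\mu^i$ is carried by $[0,T]\times O_i$.

\medskip\noindent\emph{Step 2: choice of the acceleration and of $n$.} Take an acceleration from Lemma \ref{lem:acc}, of size at most $\eps\wedge r$, for which \eqref{good} has probability greater than $1-\eps$. We shall ask a few more times that its size be small. None of these requests depends on $n$.

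By \eqref{small}, each $\wt\mu^i$ tends to $\mu^i$ in probability as the size tends to $0$. By the portmanteau theorem, for small size,
\[
\E\Big[\wt\mu^0(E\setminus U_r)+\sum_{i=1}^k\wt\mu^i\big([0,T]\times(B_M\setminus O_i)\big)\Big]<2\eps .
\]
The measure $\wt\mu^i$ is carried by the time $\wt\theta_i$, which lies in $I_i$ when \eqref{good} holds. So the open set $O:=U_r\cup\bigcup_i(I_i\times O_i)$ satisfies $\E[\wt\mu(E\setminus O)]<3\eps$. Conditioning on $\wt W$ shows that $\wt p_n$ converges stably to $\wt\mu$. By \eqref{port} we can fix $n$ with $\Pm[\wt p_n\notin O]<3\eps$ and $\df(Y^n)\le\eps$. Put
\[
\wh Y_t:=\wt Y^n_{\phi(t)\wedge\wt\tau_n},\qquad\wh\tau:=\psi(\wt\tau_n),\qquad\wh p:=(\wh\tau,\wh Y_{\wh\tau}).
\]
If $\wt p_n\in U_r$, then $\wh p\in U$, because $0\le\wt\tau_n-\wh\tau\le r$. If $\wt p_n\in I_i\times O_i$ and \eqref{good} holds, then $\rho_i<\wh\tau<\rho_i+\delta_i/\kappa_i$. Hence $\wh\tau<\theta_i<\wh\tau+\eps$, and again $\wh p\in U$. Therefore
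\begin{equation}\label{land}
\Pm[\wh p\notin U]\le4\eps .
\end{equation}

\medskip\noindent\emph{Step 3: the accelerated process has a small defect.} The process $\wh Y$ is an $M$--process. It is constant after $\wh\tau$, and before $\wh\tau$ its integrand is $\wh Z=\sqrt{\phi'}\wt Z^n_\phi$. In particular $\int_{\psi(s)}^T|\wh Z|^2\ud t\le L$. Up to time $\wh\tau$, its finite variation term is $\wt V^n_\phi+\int e_t\ud t$, where
\[
e_t:=f(t,\wh Y_t,\wh Z_t)-\phi'(t)\wt f\big(\phi(t),\wh Y_t,\wt Z^n_{\phi(t)}\big).
\]
For $K>0$ define, with all suprema taken over $y\in B_M$,
\[
\Delta:=\sup_{\phi(t)\le T,\,|z|=1}|q(t,y,z)-\wt q(\phi(t),y,z)|,\qquad D_K(t):=\sup_{|z|\le K}|g-\wt g|(t,y,z).
\]
Let $\eps_K$ be twice the supremum of $|g|/|z|^2$ over $|z|>K$, and let $G_K$ be the supremum of $|g|$ over $|z|\le K$. By \ref{F2}, $\eps_K\to0$ as $K\to\infty$.

By homogeneity, $q$ contributes at most $\Delta|\wh Z_t|^2$ to $|e_t|$. The contribution of $g$ is at most $D_K(t)+\eps_K|\wh Z_t|^2$ outside the windows, and at most $G_K(1+\phi'(t))+\eps_K|\wh Z_t|^2$ inside them. So
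\[
\int_{\psi(s)}^{\wh\tau}|e_t|\ud t\le L(\Delta+\eps_K)+\int_0^TD_K(t)\ud t+2G_K\sum_i\delta_i .
\]
By \eqref{small} and the continuity of $q$, the bounded variables $\Delta$ and $\int D_K\ud t$ tend to $0$ in probability with the size. Take $K$ large and then the size small. The defect of $\wh Y$ on $[\psi(s),\wh\tau]$ is then at most $2\eps$. By \eqref{small} we may also require
\begin{equation}\label{more}
\E|\wt\xi-\xi|\le\eps,\qquad\Pm\Big[\int_0^T|\wt\alpha^2-\alpha^2|\ud t>\tfrac12\Big]\le\eps .
\end{equation}

\medskip\noindent\emph{Step 4: switching.} Fix $j\le j'$. Call an index $l\in[j,j']$ \emph{eligible} if
\[
\wh\tau<\tau_l<\wh\tau+\eps\quad\text{and}\quad|Y^l_{\tau_l}-\wh Y_{\wh\tau}|<\eps .
\]
This event belongs to $\G_{\tau_l}$. Let $\sigma$ be the least $\tau_l$ among the eligible indices, and let $l^*$ be the least eligible index attaining it. If there is none, put $\sigma:=T$ and $l^*:=j$. Then $\sigma\ge\wh\tau$ is a stopping time and $l^*$ is $\G_\sigma$--measurable. Let $\eta:=Y^{l^*}_\sigma$.

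Suppose that $\wh p\in U$ and $\wh\tau<T$. The two conditions above describe an open set that meets $S$, so infinitely many $l$ satisfy them. If instead $\wh\tau=T$, then $\sigma=T$, $\wh Y_T=\wt\xi$ and $\eta=\xi$. By \eqref{land}, we can fix $j'$ so large that
\begin{equation}\label{match}
\sigma\le\wh\tau+\eps\quad\text{and}\quad|\wh Y_\sigma-\eta|\le\eps+|\wt\xi-\xi|\quad\text{with probability at least }1-5\eps .
\end{equation}
On $[0,\sigma]$, let $\bar Y^j$ be given by Lemma \ref{lem:solv}, with final value $\eta$, level $c+\gamma$ and defect at most $\eps/j$. On $[\sigma,T]$, put $\bar Y^j:=Y^{l^*}$. Then $\df(\bar Y^j)\le\eps/j+\sum_{l\ge j}\df(Y^l)$, so $(\bar Y^j)$ is a null sequence of level $c+\gamma$.

\medskip\noindent\emph{Step 5: conclusion.} We apply Lemma \ref{lem:ws} to $\wh Y$ and $\bar Y^j$ on $[\psi(s),\sigma]$. By Step 3, \eqref{more} and \eqref{match}, both defects on this interval and $\E|\wh Y_\sigma-\eta|$ are at most $C\eps$. When $\sigma\le\wh\tau+\eps$,
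\[
\int_{\psi(s)}^\sigma(\alpha^2+|\wh Z|^2)\ud t\le L+\int_0^T|\wt\alpha^2-\alpha^2|\ud t+2\varpi(\eps),\qquad\varpi(\eps):=\sup_t\int_t^{(t+\eps)\wedge T}\alpha^2\ud u .
\]
Hence, for every $j$,
\[
\E\int_{\psi(s)}^\sigma|\wh Y_t-\bar Y^j_t|^2\ud t\le\Gamma_{L+1}\big(C\eps+\Pm[\varpi(\eps)>\tfrac14]\big)=:\chi(\eps),
\]
and $\chi(\eps)\to0$ as $\eps\to0$. If $t\in[s,\wt\tau_n)$ lies outside the windows, then $t\in[\psi(s),\sigma]$ and $\wh Y_t=\wt Y^n_t$. By \eqref{sL},
\[
\|\bar Y^j-\wt Y^n\|\le\gamma/2+2M\eps+\sqrt{T\chi(\eps)} .
\]
This is at most $\gamma$ for $\eps$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(Y^n)$ be a null sequence of level $c$, and let $\gamma_1\in(0,1]$. Proposition \ref{prop:key} gives a process $X^1:=\wt Y^n$ and a null sequence all of whose members are within $\gamma_1$ of $X^1$.

Suppose that we have an $\mathbb L$--valued variable $X^k$ and a null sequence within $\gamma_k$ of it. By \eqref{small}, choose $\gamma_{k+1}\le\gamma_k/2$ such that $\|\wt X^k-X^k\|\le\gamma_k$ for every acceleration of size at most $\gamma_{k+1}$. Apply Proposition \ref{prop:key} to this null sequence, with $\gamma_{k+1}$. We get a new null sequence within $\gamma_{k+1}$ of an accelerated member $X^{k+1}$ of the old one. Since $\wt W$ has the law of $W$, we have $\|X^{k+1}-\wt X^k\|\le\gamma_k$. Thus $\|X^{k+1}-X^k\|\le2\gamma_k$.

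So $X^k$ converges to some $X$, and $\|X-X^1\|\le4\gamma_1$. All the null sequences have level $c+2\gamma_1$. Picking from the $k$--th one a member with defect at most $1/k$ gives a null sequence that converges to $X$. By Lemma \ref{lem:closed}, $X$ is a solution. We have proved:
\begin{quote}
$(*)$ For every null sequence and every $\gamma\in(0,1]$, there are an index $n$, an acceleration of size at most $\gamma$ and a solution $X$ with $\|\wt Y^n-X\|\le4\gamma$.
\end{quote}
Null sequences exist by Lemma \ref{lem:solv}, so $\mathfrak S\ne\emptyset$. By Lemma \ref{lem:red} it is enough to prove the other two claims for null sequences. In $(*)$, the pair $(\wt W,\wt Y^n)$ has the law of $(W,Y^n)$, which is therefore within $C\gamma$ of $\mathfrak S$. As $(*)$ applies to every subsequence, \eqref{shadow} follows.

If $Y$ is the only solution, then $X=Y$ in $(*)$, and
\[
\|Y^n-Y\|=\|\wt Y^n-\wt Y\|\le4\gamma+\|Y-\wt Y\| .
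\]
By \eqref{small}, again along every subsequence, $\|Y^n-Y\|\to0$. Lemma \ref{lem:closed} gives \eqref{strong}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
Theorem \ref{thm:main} shows that (i) implies (ii), and the choice $\xi^n=\xi$ shows that (iii) implies (i). For any solution, $\int Z\ud W$ is a BMO martingale by \eqref{energy}. By \ref{F3} and Girsanov's theorem for BMO martingales \cite{Kaz}, each $a_j\cdot Y_t+\ell t$ is a bounded submartingale under some equivalent measure. So all solutions are bounded in terms of the supremum of the terminal value. The solutions in (iii) thus form an approximating sequence. Their energies are bounded in $L^2$, and so (ii) implies (iii).
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The least--squares method}
The deep BSDE method of E, Han and Jentzen \cite{EHJ} runs the equation forwards and minimizes the terminal mismatch. Han and Long \cite{HL} showed, under Lipschitz assumptions, that a small loss implies a small error. We obtain the same conclusion for quadratic systems.

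Let $M-1$ be a bound for all solutions of \eqref{bsde}, and let $t_i:=iT/n$. A \emph{control} consists of $Y^n_0\in B_M$ and $\G_{t_i}$--measurable matrices $Z^n_{t_i}$ with $|Z^n_{t_i}|\le n^{1/4}$. It defines
\[
Y^n_{t_{i+1}}:=Y^n_{t_i}-\int_{t_i}^{t_{i+1}}f(t,Y^n_{t_i},Z^n_{t_i})\ud t+Z^n_{t_i}(W_{t_{i+1}}-W_{t_i}),
\]
the recursion being frozen once $Y^n$ leaves $B_M$. Both processes are extended as step functions. The \emph{loss} is $\E|Y^n_T-\xi|^2$.

\begin{corollary}
The infimum of the loss tends to $0$ as $n\to\infty$. Every sequence of controls whose loss tends to $0$ satisfies \eqref{shadow}, and it satisfies \eqref{strong} if the solution is unique.
\end{corollary}

\begin{proof}
Before freezing, the increments of $Y^n$ and its remainder are bounded by
\[
Cn^{-1/2}+n^{1/4}\sup_{|t-u|\le T/n}|W_t-W_u|,
\]
which tends to $0$ in $L^2$. Take a solution $(Y,Z)$, put $Y^n_0:=Y_0$, and choose controls $Z^n\to Z$ in $\mathbb H^2$. By \ref{F1} and the discrete Gronwall lemma, applied pathwise, $\sup|Y^n-Y|\to0$ in probability. So the loss tends to $0$.

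Conversely, the probability of freezing is at most the loss. Setting $Y^n$ equal to $0$ after freezing gives an approximating sequence, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Approximations driven by general martingales}
For each $n$, consider a stochastic basis that carries a square--integrable $\R^m$--valued martingale $X^n$, with $X^n_0=0$ and $\langle X^n\rangle=C^n\mathrm I_m$. The filtration is arbitrary and the predictable process $C^n$ may jump, so discrete time is included. Let $(Y^n,Z^n,N^n)$ satisfy an equation of the type studied in \cite{PPS1},
\[
Y^n_t=\xi^n+\int_t^Tf^n(s,Y^n_{s-},Z^n_s)\ud C^n_s-\int_t^TZ^n_s\ud X^n_s-\int_t^T\ud N^n_s ,
\]
with $Y^n$ adapted, $Z^n$ predictable, and $N^n$ a martingale null at $0$. To evaluate the data along paths that are not Brownian, we add one assumption.

\begin{enumerate}[label=\textbf{(F5)},leftmargin=*]
\item\label{F5} The maps $q$ and $g$ are jointly continuous in $(t,\omega,y,z)$, and $\xi$ is continuous at $\Pm$--almost every path.
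\end{enumerate}
In the following conditions, random quantities converge in probability.
\begin{enumerate}[label=\textbf{(S\arabic*)},leftmargin=*]
\item\label{S1} (Driver.) $|\Delta X^n|\le\delta_n$ for constants $\delta_n\to0$, and $\sup_t|C^n_t-t|\to0$. We let $W^n$ be continuous processes with $\sup|W^n-X^n|\to0$.
\item\label{S2} (Consistency.) $\xi^n-\xi(W^n)\to0$ and $\int_0^T|f^n(s,\cdot)-f(s,W^n,\cdot)|(Y^n_{s-},Z^n_s)\ud C^n_s\to0$.
\item\label{S3} (Stability.) The $Y^n$ are uniformly bounded, the energies $\int_0^T|Z^n|^2\ud C^n$ are bounded in probability, and $\sup|\delta_nZ^n|+\sup|N^n|\to0$.
\end{enumerate}

\begin{theorem}\label{thm:lax}
Under \ref{F1}--\ref{F5} and \ref{S1}--\ref{S3}, we have $\mathbf d(\mathrm{Law}(W^n,Y^n),\mathfrak S)\to0$. If \eqref{bsde} has a unique solution $(Y,Z)$, then $(X^n,Y^n)$ converges in law to $(W,Y)$ for the Skorokhod topology. In particular $Y^n_0\to Y_0$ in probability.
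\end{theorem}

The proof, given in Appendix \ref{app:lax}, reproduces the scheme in the Brownian filtration and then applies Theorem \ref{thm:main}.

\begin{remark}
Condition \ref{S3} is a hypothesis on the scheme, and some such hypothesis is needed. Cheridito and Stadje \cite{CS} show that quadratic backward difference equations can explode even when $d=1$. For the simple random walk with $m=1$ we have $N^n=0$. Apart from the uniform bound, \ref{S3} then only says that $\int Z^n\ud X^n$ has tight quadratic variation and vanishing jumps. Both are necessary if this martingale is to converge to a continuous one.
\end{remark}

\begin{remark}
A bounded solution of \eqref{bsde} in a larger filtration, for which $W$ is still a Brownian motion, is a constant sequence satisfying \ref{S1}--\ref{S3}. Under \ref{F5}, every such weak solution is therefore a limit in law of strong solutions, and uniqueness among strong solutions implies uniqueness among these weak ones.
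\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:acc}}\label{app:acc}
We use induction on $k$, and show in addition that $\rho_1$ can be taken strictly larger than any given stopping time $\theta_0<\theta_1$. The case $k=0$ is trivial. Take an acceleration for $\theta_2,\dots,\theta_k$ and $\eps/2$, with $\rho_2>\theta_1$, and call its Brownian motion $W'$. If $k=1$, put $W':=W$ and $\rho_2:=\infty$.

We add a first window with $\theta_0<\rho_1<\theta_1$. On the event $\{\rho_2<\rho_1+\delta_1\}\in\G_{\rho_2}$ we cancel the later windows by setting $\rho_i:=\infty$ for $i\ge2$. As $\delta_1\to0$, the probability of this event tends to $0$, and $\sup|\wt W-W'|\to0$ in probability. Both limits are uniform in $\rho_1$ and $\kappa_1$. The inequalities in \eqref{good} are strict. By \eqref{lusin} we can thus fix $\delta_1<\eps^2/4$ so that, whatever $\rho_1$ and $\kappa_1$, they hold for all $i\ge2$ with probability greater than $1-\eps/2$.

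Since $\theta_1$ is predictable, we can choose $\rho_1\in(\theta_0,\theta_1)$ with $\Pm[\theta_1\notin I_1]<\eps/6$. Then we choose $\kappa_1$ with $\Pm[\theta_1\le\rho_1+\delta_1/\kappa_1]<\eps/6$. The paths $\wt W$ and $W$ agree up to $\rho_1$, so $\wt\rho_1=\rho_1$. As they have the same law, $\Pm[\wt\theta_1\notin I_1]=\Pm[\theta_1\notin I_1]<\eps/6$. \qed

\section{Proof of Lemma \ref{lem:lyap}}\label{app:lyap}
(i) Choose $\lambda_j>0$ with $\sum_j\lambda_ja_j=0$, and $\beta>2\ell$. For $h(x):=\sum_j\lambda_j(\mathrm e^{\beta a_j\cdot x}-1)$, the left--hand side of \ref{F4} is at least
\[
\sum_j\lambda_j\beta\,\mathrm e^{\beta a_j\cdot x}\big((\beta/2-\ell)|z^\top a_j|^2-\ell\big).
\]
So a large multiple of $h$ works.

(ii) We use nested exponentials, following \cite{BF,XZ}. Put $H_{d+1}:=0$, $H_i:=\exp(\beta_ix_i^2+H_{i+1})$, $P_i:=H_1\cdots H_i$ and $h:=H_1-H_1(0)$. Let $\eta_i:=\sum_j\partial_j(\log H_i)z^j$, with the convention $P_{d+1}\eta_{d+1}=0$. Then
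\[
D^2h[z]=\sum_iP_i\big(2\beta_i|z^i|^2+|\eta_i|^2\big),\qquad(\partial_ih)z^i=2P_i\beta_ix_iz^i=P_i\eta_i-P_{i+1}\eta_{i+1}.
\]
Write $\lambda q^i=z^i\cdot l^i+r^i$, with $|l^i|\le C|z|$ and $|r^i|\le C\sum_{j<i}|z^j|^2$. Summation by parts and Young's inequality give
\[
\tfrac12D^2h[z]-\lambda Dh\cdot q\ge\sum_j\Big(P_j\beta_j-CP_d-C\sum_{i>j}P_i\beta_i\Big)|z^j|^2 .
\]
On $B_{2M}$, the ratios $P_i/P_j$ with $i>j$ are bounded in terms of $\beta_{j+1},\dots,\beta_d$. Choosing $\beta_d,\dots,\beta_1$ in turn makes every bracket at least $2$. Finally, $|Dh\cdot g|\le|z|^2+C$. \qed

\section{Proof of Lemma \ref{lem:solv}}\label{app:solv}

\emph{Step 1: Markovian data.} Let $F$ be a deterministic generator on $[t_0,t_1]$, of quadratic growth, satisfying \ref{F3}, \ref{F4} and \ref{F1} with deterministic $\alpha$. Let the terminal value be $\varphi(W_{t_1}-W_{t_0})$, where $\varphi$ is Borel and $|\varphi|_a+\ell t_1\le c$. We show that there is an exact solution of level $c$ whose value at $t_0$ is deterministic.

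Take $M$ with $\{|y|_a\le c\}\subset B_M$, and let $\Pi$ be the projection onto $B_M$. Put $F_n(t,y,z):=(1\wedge(2-|z|/n)^+)F(t,\Pi y,z)$. This generator is bounded and Lipschitz, with deterministic constants of order $\alpha^2$ in $y$ and $\alpha$ in $z$. Picard iteration, as in \cite{PPS1}, gives a solution of the form $Y^n_t=u_n(t,W_t-W_{t_0})$. By \ref{F3} and Girsanov's theorem it has level $c$, so the projection is inactive. By \eqref{energy}, $\E\int|F_n(t,Y^n_t,Z^n_t)|\ud t\le C$.

Take a partition $(s_i)$ of mesh $\delta$. The process equal to $\E_t[Y^n_{s_i}]$ on $[s_{i-1},s_i)$ is within $C\delta$ of $Y^n$ for $\|\cdot\|$. It is a Gaussian average of $u_n(s_i,\cdot)$. So it converges pointwise along any subsequence on which these functions converge weakly$^*$ in $L^\infty$. Hence $(Y^n)$ is totally bounded for $\|\cdot\|$. By Lemma \ref{lem:closed}, whose proof uses only the growth bound from \ref{F2}, a subsequence converges in $\mathcal S^2\times\mathbb H^2$. The cut--off factor tends to $1$ in measure, so the limit is the required solution.

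\medskip
\emph{Step 2: deterministic $\sigma$.} We construct $Y$ of level $c$. Take a partition $(t_i)$ of $[0,\sigma]$, and round the increments of $W$ along it to a finite set. Let $\mathcal H_t$ be the finite $\sigma$--field generated by the rounded increments completed by time $t$. We refine the partition and the rounding so that the rounded path converges uniformly to $W$. Every bounded $\G_t$--measurable variable in a separable Banach space is then the $L^2$--limit of its conditional expectations given $\mathcal H_t$.

Put $f'(t,\cdot):=\E[f(t,\cdot)|\mathcal H_t]$, define $q'$ and $g'$ in the same way, and let $\eta':=\E[\eta|\mathcal H_\sigma]$. On $[t_{i-1},t_i)$ and on each atom of $\mathcal H_{t_{i-1}}$, the generator $f'$ is as in Step 1, with the same \ref{F3} and \ref{F4}. Backward induction gives an exact solution $(Y,Z)$ of level $c$ for the data $(\eta',f')$. Its energy is bounded in $L^2$, uniformly over all choices.

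Redefine $Y_\sigma:=\eta$. With $\eps_K$ as in the proof of Proposition \ref{prop:key}, and suprema over $y\in B_M$,
\[
\df(Y)\le\E|\eta-\eta'|+\E\int_0^\sigma\sup_{|z|\le K}|g-g'|\ud t+C\eps_K+C\,\E\Big[\sup_{t,\,|z|=1}|q-q'|^2\Big]^{1/2}.
\]
Under refinement the first two terms tend to $0$. So does the last. This follows from Doob's inequality when $q$ is an adapted step process in $t$. The general case follows by uniform approximation, using the continuity of $q$ and Doob's inequality again. Since $K$ is arbitrary, the defect can be made as small as we wish.

\medskip
\emph{Step 3: general $\sigma$.} We may assume that $\sigma>0$. Take a partition $(t_i)_{i\le N}$ of $[0,T]$ of mesh $\delta$. For $i=N,\dots,1$, let $Y^i$ be given by Step 2 on $[0,t_i]$, with level $c+\ell\delta$ and defect at most $\delta/N$. Its final value is $Y^{i+1}_{t_i}$ on $\{\sigma>t_i\}$, $\eta$ on $\{t_{i-1}<\sigma\le t_i\}$, and $0$ otherwise. Put $Y:=Y^i$ on $[t_{i-1},t_i]\cap[0,\sigma]$. Applying \eqref{energy} between $\sigma$ and the next point of the partition, with $x=\eta$, gives $\E|Y_\sigma-\eta|^2\le C\delta$. It remains to redefine $Y_\sigma:=\eta$ and to take $\delta$ small. \qed

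\section{Proof of Theorem \ref{thm:lax}}\label{app:lax}
We use the standard passage from relaxed to strong controls; see El Karoui and Tan \cite{ET}. We carry it out on the time scale of the energy, where the set of controls is compact. Let $H$ be the set of unit vectors $v=(v^0,v^1)\in\R_+\times\R^{d\times m}$. Let $\bar v$ be the $(m+d)\times m$ matrix with blocks $v^0\mathrm I_m$ and $v^1$. Put $\bar f(t,\omega,y,v):=(v^0)^2f(t,\omega,y,v^1/v^0)$ for $v^0>0$, and $\bar f:=q(t,\omega,y,v^1)$ for $v^0=0$. By \ref{F2} and \ref{F5}, $\bar f$ is bounded and continuous for $y\in B_M$.

\medskip
\emph{Step 1: a relaxed limit.} Set $Z^n$ to $0$ wherever $\delta_n|Z^n|>\eps_n$, with $\eps_n\to0$ slowly. The equation for $Y^n$ then holds with $f(\cdot,W^n,\cdot)$ in place of $f^n$ and without $N^n$, up to a remainder that tends to $0$ uniformly in probability. Put
\[
A^n:=\int_0^\cdot(1+|Z^n|^2)\ud C^n,\qquad\beta^n_u:=T\wedge\inf\{t:A^n_t\ge u\},\qquad v^n:=\frac{(1,Z^n)}{\sqrt{1+|Z^n|^2}} .
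\]
Since $\Delta C^n\le\delta_n^2$, the jumps of $A^n$, $X^n$ and $\int Z^n\ud X^n$ tend to $0$ uniformly. The bracket of $(X^n,\int Z^n\ud X^n)$ is $\int\bar v^n(\bar v^n)^\top\ud A^n$.

Consider the processes $(C^n,X^n,\int Z^n\ud X^n,Y^n)$ time--changed by $\beta^n$, together with $W^n$, $A^n_T$ and the measures $\mathbf 1_{\{u\le A^n_T\}}\ud u\,\delta_{v^n(\beta^n_u)}(\ud v)$. By the tightness criteria and the martingale limit theorems of \cite[Chapters VI, VIII and IX]{JS}, every subsequence has a further one along which they converge in law. Call the limit $(\mathsf C,\mathsf X,\mathsf M,\mathsf Y,W,\bar u,\ud u\,\nu_u(\ud v))$. The four processes are continuous, $W$ is a Brownian motion, and $\nu_u=0$ for $u>\bar u$. In the filtration generated by $(\mathsf X,\mathsf M,\mathsf Y,\nu)$, the pair $(\mathsf X,\mathsf M)$ is a martingale with bracket $\iint\bar v\bar v^\top\nu_u(\ud v)\ud u$. Moreover
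\begin{gather*}
\mathsf C=\iint(v^0)^2\nu_u(\ud v)\ud u,\qquad\mathsf C_{\bar u}=T,\qquad\mathsf X=W\circ\mathsf C,\\
\mathsf Y=\mathsf Y_0-\iint\bar f(\mathsf C_u,W,\mathsf Y_u,v)\nu_u(\ud v)\ud u+\mathsf M,\qquad\mathsf Y_{\bar u}=\xi(W).
\end{gather*}
In a Skorokhod representation, $A^n$ converges to the inverse $\mathsf C^{-1}$ at its continuity points. So $(W^n,Y^n)$ converges in law to $(W,\mathsf Y\circ\mathsf C^{-1})$ in $C([0,T];\R^m)\times\mathbb L$. The convergence is uniform if $\mathsf Y$ is constant on every interval on which $\mathsf C$ is constant.

\medskip
\emph{Step 2: ordinary controls.} By El Karoui and M\'el\'eard \cite{EM}, on an extension of the basis we have $(\mathsf X,\mathsf M)=\iint\bar v\,\mathsf B(\ud u,\ud v)$, where $\mathsf B$ consists of $m$ orthogonal continuous martingale measures with intensity $\nu_u(\ud v)\ud u$.

Fix $u_0$ with $\Pm[\bar u>u_0]$ small. Cut $H$ into finitely many small cells $H_i$, and pick $v_i\in H$ near $H_i$ with $v_i^0>0$. Write $\mathsf B(\ud u,H_i)=\sqrt{\nu_u(H_i)}\,\ud B^i_u$, with independent Brownian motions $B^i$. Approximate $\nu_u(H_i)$ in $L^1$ by strictly positive adapted step processes $w_i$ on $[0,u_0]$. Then
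\[
\sum_i\bar v_i\int\sqrt{w_i}\,\ud B^i\quad\text{and}\quad\sum_i(v^0_i)^2\int w_i\,\ud u
\]
are uniformly close in probability to $(\mathsf X,\mathsf M)$ and $\mathsf C$. After multiplying the $w_i$ by a factor slightly less than $1$, the second process stays below $T$ with high probability.

Now refine the grid of the step processes. For each grid interval $[u,u+\delta]$ and each $i$ in turn, spend an amount $(v^0_i)^2w_i(u)\delta$ of real time as follows. Put $Z':=v^1_i/v^0_i$ and $Y':=\mathsf Y_u$, and let $W'$ run at constant speed through the increments of $v^0_i\sqrt{w_i(u)}B^i$ over $[u,u+\delta]$. After $u_0$, put $Z':=0$ and $Y':=\mathsf Y_{u_0}$, and continue $W'$ independently.

Then $W'$ is a Brownian motion in a filtration to which $Y'$ and $Z'$ are adapted. At the end of each grid interval, $(W',\int Z'\ud W')$ and the elapsed time equal the two sums displayed above. By the continuity of $\bar f$, the remainder of $(Y',Z')$ and the difference $Y'_T-\xi(W')$ can be made arbitrarily small in probability. The same holds for the distance between $(W',Y')$ and $(W,\mathsf Y\circ\mathsf C^{-1})$.

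\medskip
\emph{Step 3: return to the Brownian filtration.} Replace $(Y',Z')$ by its samples along a fine deterministic partition $(t_i)$. The jumps of $Y'$ are small, so the remainder stays small. The increments of $W'$ after $t_i$ are independent of the past. By successive conditional distributions we may therefore assume, without changing the joint law, that $(Y'_{t_i},Z'_{t_i})$ is a Borel function of $W'_{\cdot\wedge t_i}$ and of one uniform variable independent of $W'$.

On the canonical space, fix $s\in(0,t_1)$. The bridge of $W$ over $[0,s]$ has an atomless law and is independent of $(W_t)_{t\ge s}$. So we can construct from it a new bridge and an independent uniform variable $\vartheta$. Let $W''$ be $W$ with the new bridge, and apply the Borel functions above to $(W'',\vartheta)$. The result is adapted to $(\G_t)$ on $[s,T]$, where $\ud W''=\ud W$. For small $s$, by \eqref{lusin}, its remainder and terminal mismatch relative to $W$ are still small.

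\medskip
\emph{Step 4: conclusion.} By Steps 2 and 3 and Lemma \ref{lem:red}, there is a null sequence $(\bar Y^k)$ such that $(W,\bar Y^k)$ converges in law to $(W,\mathsf Y\circ\mathsf C^{-1})$. By Theorem \ref{thm:main}, this law lies in the closure of $\mathfrak S$. This proves the first claim.

If the solution is unique, then $\bar Y^k\to Y$ uniformly in probability, and $Y$ is continuous. By construction, $\bar Y^k$ reproduces in law, in vanishing time, the oscillation of $\mathsf Y$ over the intervals on which $\mathsf C$ is constant. This oscillation must therefore be zero, and the convergence in Step 1 is uniform. \qed

\begin{thebibliography}{99}\small
\bibitem{BF} A. Bensoussan and J. Frehse. Smooth solutions of systems of quasilinear parabolic equations. \emph{ESAIM Control Optim. Calc. Var.} 8, 2002.
\bibitem{Bis} J.-M. Bismut. Conjugate convex functions in optimal stochastic control. \emph{J. Math. Anal. Appl.} 44, 1973.
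\bibitem{BDM} P. Briand, B. Delyon and J. M\'emin. On the robustness of backward stochastic differential equations. \emph{Stochastic Process. Appl.} 97, 2002.
\bibitem{CRV} C. Castaing, P. Raynaud de Fitte and M. Valadier. \emph{Young Measures on Topological Spaces}. Kluwer, 2004.
\bibitem{CS} P. Cheridito and M. Stadje. BS$\Delta$Es and BSDEs with non-Lipschitz drivers: comparison, convergence and robustness. \emph{Bernoulli} 19, 2013.
\bibitem{EHJ} W. E, J. Han and A. Jentzen. Deep learning-based numerical methods for high-dimensional parabolic partial differential equations and backward stochastic differential equations. \emph{Commun. Math. Stat.} 5, 2017.
\bibitem{EM} N. El Karoui and S. M\'el\'eard. Martingale measures and stochastic calculus. \emph{Probab. Theory Related Fields} 84, 1990.
\bibitem{ET} N. El Karoui and X. Tan. Capacities, measurable selection and dynamic programming, Part II. arXiv:1310.3364.
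\bibitem{FHT} S. Fan, Y. Hu and S. Tang. Systems of quadratic BSDEs with unbounded terminal data. arXiv:2611.29271.
\bibitem{FdR} C. Frei and G. dos Reis. A financial market with interacting investors: does an equilibrium exist? \emph{Math. Financ. Econ.} 4, 2011.
\bibitem{HL} J. Han and J. Long. Convergence of the deep BSDE method for coupled FBSDEs. \emph{Probab. Uncertain. Quant. Risk} 5, 2020.
\bibitem{HR} J. Harter and A. Richou. A stability approach for solving multidimensional quadratic BSDEs. \emph{Electron. J. Probab.} 24, 2019.
\bibitem{HSZ} U. Horst, E. Schmidek and H. Zhang. Multidimensional quadratic BSDEs with weak interactions and their applications in mean-field games of controls. arXiv:2606.27640.
\bibitem{HT} Y. Hu and S. Tang. Multi-dimensional backward stochastic differential equations of diagonally quadratic generators. \emph{Stochastic Process. Appl.} 126, 2016.
\bibitem{JZ} J. Jackson and G. \v Zitkovi\'c. Existence and uniqueness for non-Markovian triangular quadratic BSDEs. \emph{SIAM J. Control Optim.} 60, 2022.
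\bibitem{JS} J. Jacod and A. N. Shiryaev. \emph{Limit Theorems for Stochastic Processes}, 2nd ed. Springer, 2003.
\bibitem{JY} G. Jia and Z. Yu. The equivalence between uniqueness and continuous dependence of solution for BSDEs with continuous coefficient. arXiv:0803.3660.
\bibitem{KN} H. Kaneko and S. Nakao. A note on approximation for stochastic differential equations. \emph{S\'eminaire de Probabilit\'es XXII}, 1988.
\bibitem{Kaz} N. Kazamaki. \emph{Continuous Exponential Martingales and BMO}. Springer, 1994.
\bibitem{Kob} M. Kobylanski. Backward stochastic differential equations and partial differential equations with quadratic growth. \emph{Ann. Probab.} 28, 2000.
\bibitem{KP} T. G. Kurtz and P. Protter. Weak limit theorems for stochastic integrals and stochastic differential equations. \emph{Ann. Probab.} 19, 1991.
\bibitem{LR} P. D. Lax and R. D. Richtmyer. Survey of the stability of linear finite difference equations. \emph{Comm. Pure Appl. Math.} 9, 1956.
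\bibitem{PPS1} A. Papapantoleon, D. Possama\"i and A. Saplaouras. Existence and uniqueness results for BSDE with jumps: the whole nine yards. \emph{Electron. J. Probab.} 23, 2018.
\bibitem{PPS2} A. Papapantoleon, D. Possama\"i and A. Saplaouras. Stability of backward stochastic differential equations: the general Lipschitz case. \emph{Electron. J. Probab.} 28, 2023.
\bibitem{PP} \'E. Pardoux and S. Peng. Adapted solution of a backward stochastic differential equation. \emph{Systems Control Lett.} 14, 1990.
\bibitem{Peng} S. Peng. Open problems on backward stochastic differential equations. In \emph{Control of Distributed Parameter and Stochastic Systems}. Kluwer, 1999.
\bibitem{Tev} R. Tevzadze. Solvability of backward stochastic differential equations with quadratic growth. \emph{Stochastic Process. Appl.} 118, 2008.
\bibitem{Wang} S. Wang. Universal existence and generic uniqueness for quadratic BSDE systems in a two-player stochastic differential game. arXiv:2609.29762.
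\bibitem{XZ} H. Xing and G. \v Zitkovi\'c. A class of globally solvable Markovian quadratic BSDE systems and applications. \emph{Ann. Probab.} 46, 2018.
\end{thebibliography}

\end{document}
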